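\documentclass[12pt,a4paper]{article}
\usepackage{amsthm,amsmath,amssymb,a4wide}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newcommand{\bR}{\mathbb R}
\newcommand{\bT}{\mathbb T}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\vfi}{\varphi}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}
\title{Almost classical solutions to total variation problems\\ in dimensions up to seven}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\bf Abstract.} Kielak, Mucha and Rybka showed that the one-dimensional total variation flow, which coincides with its resolvent, preserves the condition $u_x\in BV$ and has almost classical solutions. We prove the corresponding theorem for the resolvent in every dimension $n\le7$. If the datum is Lipschitz and its gradient is in $BV$, then the same holds for the solution, up to the boundary. The equation holds pointwise on level surfaces, and there are finitely many essential facets, none of them degenerate. Nothing is assumed about the facets of the datum. Two examples mark the limits of the result: the gradient of the resolvent may fail to be in $BV$ for every $n\ge8$, and the $L_\infty(0,T;BV)$ bound for the gradient of the flow fails for every $n\ge2$.

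\section{Introduction}

We are concerned with the total variation flow
\begin{equation}\label{flow}
u_t-\dv\frac{\nabla u}{|\nabla u|}=0,\qquad u(0)=u_0,
\end{equation}
and with its resolvent problem
\begin{equation}\label{res}
u-t\dv\frac{\nabla u}{|\nabla u|}=f,
\end{equation}
in an $n$-dimensional domain $\Omega$. We write $u=R_tf$ for the solution of (\ref{res}). It is one implicit Euler step for (\ref{flow}), and it is also the Rudin--Osher--Fatemi denoising of an image $f$. For $n=1$ the solution of (\ref{flow}) is $R_tu_0$, so there the two problems are the same.

Solutions have flat parts, called facets, and the gradient usually jumps at their edges. Thus $\nabla u\in BV$ is the natural second order regularity, even for smooth data. Kielak, Mucha and Rybka \cite[Theorems 2.1, 2.2 and 3.1]{KMR} established it for both problems when $n=1$, with Dirichlet conditions, for data whose derivative is in $BV$ and which have finitely many essential facets. They also showed that the equation holds pointwise in a suitable sense, and they called such solutions almost classical. They point out that their method is confined to one dimension.

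The subsequent results fall into two groups.

1) For $n=1$ the theory is well developed, see \cite{BF,BCNO,MuR,MaR,Br19} and the survey \cite{GKL}. In particular, second order $BV$ regularity is preserved, and $BV$ data produce finitely many moving facets for almost every $t$.

2) For $n\ge2$ the estimates known to us are of at most first order. Caselles, Chambolle and Novaga \cite{CCN} proved H\"older and Lipschitz estimates for (\ref{res}) when $n\le7$, see also \cite{Me}. Porretta \cite{Po} proved Lipschitz estimates in all dimensions and all smooth domains, and Sobolev estimates in convex domains; see \cite{LS} for a recent proof of an $H^1$ bound. The formation of facets at extrema is shown in \cite{Ja}. The question whether $\nabla R_tf\in BV$ for $n\ge2$ goes back, as far as we recall, to Brezis \cite{Br19,Br23}. We know of no earlier answer, even for smooth $f$ in the plane.

Our main result answers this question for Lipschitz data with gradient in $BV$. This class is invariant under $R_t$ if $n\le7$, and in general it is not if $n\ge8$. For $n=1$ we recover the theorem of \cite{KMR} without its hypothesis on facets, with one necessary correction. For $n\ge2$ our positive result concerns (\ref{res}) and not (\ref{flow}). There is a reason for this: we show that the bound $\nabla u\in L_\infty(0,T;BV)$ of \cite{KMR} is false for the flow as soon as $n\ge2$.

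As in \cite{CCN}, we start from the fact that level surfaces of $u$ have prescribed mean curvature, are regular for $n\le7$, and do not touch. The new step is a comparison of {\it three} neighboring level surfaces. The widths of the two layers between them are positive solutions of two linear symmetric elliptic equations. Testing each equation with the solution of the other one bounds the change of slope from one layer to the next. The bound does not deteriorate when the slope vanishes, so we never have to locate the edges of facets.

Section 2 contains the definitions and the statements. The main theorem is proved in Section 3. Section 4 deals with the one-dimensional flow, and Section 5 with the two counterexamples.

\section{Admissible functions and the main result}

We treat two boundary value problems.

\smallskip
(N) $\Omega$ is a connected open subset of a flat torus with smooth, possibly empty, boundary, and $\cJ(u)=\int_\Omega|Du|$. This covers the Neumann problem in any smooth bounded domain of $\bR^n$, convex or not, and the periodic problem.

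\smallskip
(D) $\Omega=\bT^{n-1}\times(0,1)$ and $\cJ(u)=\int_\Omega|Du|+\int_{\partial\Omega}|u-a|$, where $a$ equals a constant $a_b$ on $\{x_n=0\}$ and a constant $a_e$ on $\{x_n=1\}$. For $n=1$ this is the Dirichlet problem of \cite{KMR}.

\smallskip
Equation (\ref{flow}) means $u_t\in-\partial\cJ(u)$ in $L_2(\Omega)$, and $R_t=(I+t\partial\cJ)^{-1}$. By \cite{ACM}, $u=R_tf$ if and only if $u\in BV\cap L_2$ and there is a vector field $z$ with
\begin{equation}\label{cal}
|z|\le1,\qquad (z,Du)=|Du|,\qquad u-f=t\dv z,
\end{equation}
whose outer normal trace is zero in case (N) and belongs to $\sgn(a-u)$ in case (D). We write $P$ for the relative perimeter, so that the boundary of the ambient domain is not counted.

\begin{definition}
A function $f$ is {\it admissible} if it is Lipschitz on $\bar\Omega$, $\nabla f\in BV(\Omega)$ and, in case (D), $f=a$ on $\partial\Omega$. The total variation of $\nabla f$ is denoted by $|D^2f|(\Omega)$.
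\end{definition}

For $n=1$ the Lipschitz condition follows from $f_x\in BV$. We then get the admissible class of \cite{KMR} with the restriction on facets removed.

\begin{definition}
Let $u\in C(\bar\Omega)$. A connected component $F\ne\bar\Omega$ of a set $\{u=\tau\}$ is an {\it essential facet} if it has a neighborhood $V$ in $\bar\Omega$ such that $u<\tau$ on $V\setminus F$ (a {\it concave} facet) or $u>\tau$ on $V\setminus F$ (a {\it convex} facet). In case (D) we also require $F\cap\partial\Omega=\emptyset$. The facet is {\it degenerate} if $|F|=0$.
\end{definition}

\begin{definition}\label{ac}
An admissible solution $u$ of (\ref{res}) is {\it almost classical} if the following holds.

(i) The set of points of $\Omega$ near which $u$ is not constant is a disjoint union of $C^2$ hypersurfaces. On each of them $u$ is constant and $u-tH=f$ at every point. Here $H$ is the divergence of the unit normal pointing towards larger values of $u$.

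(ii) There are finitely many essential facets, none is degenerate, and on each of them
\begin{equation}\label{fac}
u|_F=\frac1{|F|}\int_Ff\ \pm\ t\,\frac{P(F)}{|F|},
\end{equation}
with the plus sign for convex facets and the minus sign for concave ones.
\end{definition}

For $n=1$ we have $H=0$ and $P(F)=2$. Thus $H$ and $\pm P(F)/|F|$ are the values of $\partial_x(\sgn\bar\circ\,u_x)$, where the composition $\sgn\bar\circ\,u_x$ of \cite{KMR} is the continuous selection of $\sgn u_x$ which is affine on essential facets and constant on the remaining intervals. Here is our main result.

\begin{theorem}\label{main}
Let $1\le n\le7$ and consider (N) or (D). For every admissible $f$ and every $t>0$, the function $u=R_tf$ is admissible and it is an almost classical solution. If $\|\nabla f\|_\infty\le\Lambda t$, then
\begin{equation}\label{est}
\|\nabla u\|_\infty\le Ct,\qquad |D^2u|(\Omega)\le C\big(t+|D^2f|(\Omega)\big),
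\end{equation}
and every essential facet has volume at least $1/C$, where $C$ depends only on $\Omega$ and $\Lambda$.
\end{theorem}

In particular, $t\mapsto\nabla R_tf$ is bounded in $BV$ on compact subsets of $(0,\infty)$, and all iterates of the implicit Euler scheme for (\ref{flow}) are almost classical. The next statement is the specialization to the setting of \cite{KMR}. Its positive part is essentially contained in the one-dimensional works quoted above.

\begin{theorem}\label{oned}
Let $n=1$, consider (D), and let $u_0$ be admissible. The solution of (\ref{flow}) is $u(t)=R_tu_0$. It satisfies $|D^2u(t)|(\Omega)\le|D^2u_0|(\Omega)$ and it has no more changes of monotonicity than $u_0$. For every $t>0$ it has finitely many essential facets, none degenerate, and
\begin{equation}\label{right}
\frac{d^+u}{dt}=\partial_x(\sgn\bar\circ\,u_x)\quad\hbox{in }L_2(0,1).
\end{equation}
The two-sided derivative exists outside a countable set of times. This set can be infinite, even for data with a single essential facet.
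\end{theorem}

In \cite[Theorem 2.1]{KMR} the exceptional set is said to be finite. The last assertion shows that this has to be read as countable when $u_0$ has infinitely many facets of zero curvature, which is allowed there.

Finally, Theorem \ref{main} extends neither to higher dimensions nor, in the form given in \cite{KMR}, to the flow.

\begin{theorem}\label{sharp}
Consider problem (N).

(a) Let $n\ge8$ and $\Omega=B\times\bT^{n-8}$, where $B$ is the unit ball of $\bR^8$. There is $f\in C^1(\bar\Omega)\cap W^{2,1}(\Omega)$ such that $\nabla R_1f\notin BV(\Omega)$.

(b) Let $n\ge2$ and $\Omega=\bT^n$. There is $u_0\in C^1(\Omega)\cap W^{2,1}(\Omega)$ such that the solution of (\ref{flow}) satisfies $\nabla u\notin L_\infty(0,T;BV(\Omega))$ for every $T>0$.
\end{theorem}

We do not know whether (a) can occur for smooth $f$, or whether the flow can leave the admissible class at a fixed positive time.

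\section{The resolvent problem}

In this section we prove Theorem \ref{main}. Dividing $u$, $f$ and $a$ by $t$, we may assume that $t=1$ and $\|\nabla f\|_\infty\le\Lambda$. The maximum principle gives $\min f\le u\le\max f$. Hence $|u-f|\le\Lambda'$, where $\Lambda'$ depends only on $\Omega$ and $\Lambda$.

In case (N) we put $X=\bar\Omega$. In case (D) we remove the boundary by reflection, as is done for $n=1$ in \cite{MaR}. We reflect $u-a$, $f-a$ and $z_1,\dots,z_{n-1}$ oddly, and $z_n$ evenly, across the faces, and we repeat this. The boundary condition for $z$ says exactly that (\ref{cal}) then holds on $\bT^{n-1}\times\bR$. The extended $f$ is $\Lambda$-Lipschitz, and on each bounded set the variation of $\nabla f$ is at most $C(1+|D^2f|(\Omega))$. We put $X=\bT^{n-1}\times\bR$ if $a_b\ne a_e$, and $X=\bT^{n-1}\times(\bR/2\mathbb Z)$ otherwise.

\subsection{Level surfaces}

Let $E$ be $\{u>\tau\}$ or $\{u\ge\tau\}$. If $E\triangle E'$ is relatively compact in a bounded, relatively open set $V\subset X$, then
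\begin{equation}\label{min}
P(E;V)-P(E';V)\le\int(\chi_E-\chi_{E'})(f-u)\le\int(\chi_E-\chi_{E'})(f-\tau).
\end{equation}
This standard fact (cf.\ \cite{CCN}) follows for a.e.\ $\tau$ from (\ref{cal}), the coarea formula and the Gauss--Green formula, and for all $\tau$ by a passage to the limit. In particular, $E$ is a $\Lambda'$-minimizer of the perimeter, that is, the left-hand side is at most $\Lambda'|E\triangle E'|$. We write $\partial E$ for the support in $X$ of the perimeter measure. We use the following regularity theorem, see \cite[Part III]{Ma} for the interior and \cite{Gr,DM} for the boundary.

\begin{quote}
(R) Let $n\le7$. If $E$ is a $\Lambda'$-minimizer, then $\partial E$ is a properly embedded $C^{1,\alpha}$ hypersurface. Its boundary is $\partial E\cap\partial X$, and there it is orthogonal to $\partial X$. Every sequence of $\Lambda'$-minimizers has a subsequence $E_j$ converging in $L_{1,loc}$ to a $\Lambda'$-minimizer $E$. Moreover, $\partial E_j\to\partial E$ locally in the Hausdorff sense, and locally in $C^1$ as single graphs with uniform $C^{1,\alpha}$ bounds.
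\end{quote}

The restriction $n\le7$ enters only through (R). A connected component of $\partial\{u>\tau\}$ or of $\partial\{u\ge\tau\}$ will be called a {\it leaf} of level $\tau$.

Let $\Sigma$ be a compact component of a boundary $\partial E$ as in (R). A {\it chart} around $\Sigma$ is a system of smooth coordinates $(y,r)\in M\times(-r_0,r_0)$ on a neighborhood of $\Sigma$ in $X$ such that:
\begin{itemize}
\item $M$ is a compact connected Riemannian manifold (a point if $n=1$), and $\partial X$ corresponds to $y\in\partial M$;
\item $\Sigma$ is a graph $r=h(y)$, and $E$ lies on its upper side;
\item $dx=dy\,dr$.
\end{itemize}
To obtain a chart, take a smooth vector field tangent to $\partial X$ and transversal to $\Sigma$. Follow its flow from a smooth hypersurface $M$ which is $C^1$-close to $\Sigma$, and let $r$ be the integral of the Jacobian along the flow lines. The same construction gives local charts near any point of $\partial E$.

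The area of a graph is $\cA(h)=\int_MA(y,h,\nabla h)\,dy$, where $A(y,r,p)$ is smooth and $A_{pp}$ is positive definite. By (\ref{min}), a leaf of level $\tau$ satisfies
\begin{equation}\label{EL}
\cA'(h)\psi=\int_M\big(\tau-f(y,h)\big)\psi\,dy .
\end{equation}
The test functions need not vanish on $\partial M$. Since $f$ is Lipschitz, Schauder theory for the conormal problem \cite{Li} turns $C^{1,\alpha}$ bounds on $h$ into $C^{2,\alpha}$ bounds. Pointwise, (\ref{EL}) says that $H=\tau-f$.

Suppose that $h,h'$ solve (\ref{EL}) with levels $\tau,\tau'$. Subtracting the equations, we find that $\delta=h'-h$ satisfies
\begin{equation}\label{lin}
Q(\delta,\psi)=(\tau'-\tau)\int_M\psi,
\end{equation}
where
\begin{equation}\label{Q}
\begin{split}
Q(v,\psi)&=\int_0^1\cA''(h+\theta\delta)[v,\psi]\,d\theta+\int_Mgv\psi\\
&=\int_M \mathbf a\nabla v\cdot\nabla\psi+\mathbf b\cdot\nabla(v\psi)+(c+g)v\psi
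\end{split}
\end{equation}
and $g=(f(y,h')-f(y,h))/\delta$, with $g=0$ where $\delta=0$. The form $Q$ is symmetric. If $h,h'$ are bounded in $C^2$ and stay in a compact part of the chart, then $\mathbf a$ is uniformly elliptic, $\mathbf a,\mathbf b,c$ are bounded in $C^1$, and $|g|\le C\Lambda$. Therefore, if $Q(v,\psi)=\int_MG\psi$ for all $\psi\in H^1(M)$, then
\begin{gather}
\|v\|_{C^1}\le C(\|v\|_{L_1}+\|G\|_\infty),\label{sch}\\
\int_Mv\le C\min_Mv\qquad\hbox{provided that }v\ge0,\ G\ge0.\label{har}
\end{gather}
The first bound is the $C^{1,\alpha}$ estimate for conormal problems \cite[Chapter 5]{Li}. The second one is the weak Harnack inequality \cite[Theorem 8.18]{GT}, applied along a chain of balls, with an even reflection at $\partial M$.

\begin{lemma}\label{touch}
Let $E'\subset E$ be $\Lambda'$-minimizers whose boundaries satisfy (\ref{EL}) in local charts, with the same Lipschitz $f$ and with levels $\tau'\ge\tau$. If a component $\Sigma'$ of $\partial E'$ meets a component $\Sigma$ of $\partial E$, then $\Sigma'=\Sigma$, their normals agree, and $\tau'=\tau$.
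\end{lemma}

{\it Proof.} At a common point the inclusion forces the normals to agree. Near this point the two surfaces are graphs $h'\ge h$, and (\ref{lin}) holds with a nonnegative right-hand side. The local weak Harnack inequality gives $h'=h$ nearby, and hence $\tau'=\tau$. Thus $\Sigma\cap\Sigma'$ is open and closed in both surfaces. \qed

\medskip
It follows that distinct leaves are disjoint. If the lower and upper essential limits of $u$ at a point were different, this point would lie on leaves of all intermediate levels. Hence $u$ is continuous on $X$, and $u=\tau$ on leaves of level $\tau$. The union of all leaves is closed. Indeed, along a monotone sequence of levels tending to $\tau$, the level sets subconverge to $\{u>\tau\}$ or $\{u\ge\tau\}$, and (R) applies. Outside this union $u$ is locally constant, and near a point of a leaf it is not. This proves property (i) of Definition \ref{ac}.

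In case (D), continuity and the symmetry of the extension give $u=a_b+k(a_e-a_b)$ on $\{x_n=k\}$ for $k\in\mathbb Z$. So $u$ attains the boundary data. If $a_b\ne a_e$, a leaf meets at most one of these hyperplanes, and its extent in the direction $x_n$ is at most $2$. Thus leaves are compact in all cases.

We next show that nearby leaves are graphs in a common chart. We do so for a sequence of data, in order to get uniform constants.

\begin{lemma}\label{tube}
Let $u_j=R_1f_j$ on the same $X$, where $\|\nabla f_j\|_\infty\le\Lambda$ and the $f_j$ are locally uniformly bounded. Suppose that $x_j$ lies on a leaf of $u_j$ and $x_j\to x$. Then, along a subsequence, there are a chart and a neighborhood $N$ of $x$ in $X$, relatively compact in the chart, with the following property. For each $j$ and each $\tau\in(\inf_Nu_j,\sup_Nu_j)$ there is a solution $h_\tau$ of (\ref{EL}) on $M$, with $f=f_j$, such that in $N$
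$$
u_j\le\tau\ \hbox{ for }r\le h_\tau(y),\qquad u_j\ge\tau\ \hbox{ for }r\ge h_\tau(y).
$$
The functions $h_\tau$ increase strictly with $\tau$. Uniformly in $j$ and $\tau$, they are bounded in $C^2$ and their graphs stay in a compact part of the chart.
\end{lemma}

{\it Proof.} Let $E_j$ be a level set of $u_j$ with $x_j\in\partial E_j$. Along a subsequence, $f_j$ converges locally uniformly, the levels converge, and $E_j\to E$ as in (R). Equation (\ref{EL}) passes to the limit. Let $\Sigma$ be the component of $\partial E$ containing $x$. It is compact, because every path in $\Sigma$ is a limit of paths contained in single leaves. Take a chart in which $\Sigma$ is the graph of $h_*$, and put $N_\ep=\{|r-h_*(y)|<\ep\}$.

We claim that for every $\eta>0$ there is $\ep>0$ such that, for large $j$, every leaf of $u_j$ meeting $N_\ep$ is a graph over $M$ with $\|h-h_*\|_{C^2}<\eta$, and its level set lies on its upper side.

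If not, there are level sets $E'_j$, along a further subsequence, having leaves which violate this conclusion and whose distance from $\Sigma$ tends to zero. We may assume that $E'_j\to E'$ and that the levels converge. Since $E_j$ and $E_j'$ are nested, so are $E$ and $E'$, and the smaller set has a level which is not lower. Moreover, $\partial E'$ meets $\Sigma$. By Lemma \ref{touch}, $\Sigma$ is a component of $\partial E'$ with the same normal. By (R) and the Schauder estimates, near $\Sigma$ the set $\partial E'_j$ is a single graph converging to $h_*$ in $C^2$. This contradiction proves the claim.

Apply the claim with a small $\eta$ to get $\ep$. Then apply it with $\eta=\ep$ to get $\ep'<\ep$, and put $N=N_{\ep'}$. If $\tau$ is as in the statement, then $\partial\{u_j>\tau\}$ meets the connected set $N$. So it contains a graph $h_\tau$ lying in $N_\ep$. An upward vertical segment in $N_\ep$ enters $\{u_j>\tau\}$ whenever it crosses the boundary of this set, so it crosses only once. Hence $\{u_j>\tau\}$ agrees in $N_\ep$ with $\{r>h_\tau\}$, up to a null set. This gives the inequalities for $u_j$ and the ordering of the graphs, which is strict by Lemma \ref{touch}. \qed

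\subsection{The second order estimate}

The following lemma is the heart of the proof. Its constant does not depend on the number of surfaces.

\begin{lemma}\label{key}
Let $h_0<\dots<h_L$ solve (\ref{EL}) on $M$ with levels $\tau_0<\dots<\tau_L$. Suppose that $\|h_i\|_{C^2}\le C_0$ and that the graphs lie in $Z=M\times(-r_1,r_1)$, where $r_1<r_0$. Let $w$ be the continuous function which equals $\tau_i$ on the graph of $h_i$, is affine in $r$ between consecutive graphs, and is constant below $h_0$ and above $h_L$. Then
$$
\|\nabla w\|_{L_\infty(Z)}\le C,\qquad|D^2w|(Z)\le C\big(1+|\partial_r^2f|(Z)\big),
$$
where $C$ depends only on the chart, $r_1$, $C_0$ and $\Lambda$.
\end{lemma}

{\it Proof.} For $i=1,\dots,L$ we set
$$
\delta_i=h_i-h_{i-1},\qquad s_i=\int_M\delta_i,\qquad\vfi_i=\frac{\delta_i}{s_i},\qquad m_i=\frac{\tau_i-\tau_{i-1}}{s_i}>0 .
$$
Note that $\sum s_i\le|Z|$. Let $Q_i$ and $g_i$ be given by (\ref{Q}) for the pair $h_{i-1},h_i$. Then
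\begin{equation}\label{phi}
Q_i(\vfi_i,\psi)=m_i\int_M\psi\quad\hbox{for all }\psi\in H^1(M),\qquad\int_M\vfi_i=1 .
\end{equation}

{\it Step 1. One layer.} We test (\ref{phi}) with $1/\vfi_i$. The term with $\mathbf b$ vanishes, and
$$
m_i\int_M\frac1{\vfi_i}=-\int_M\frac{\mathbf a\nabla\vfi_i\cdot\nabla\vfi_i}{\vfi_i^2}+\int_M(c+g_i)\le C .
$$
Since $\int_M1/\vfi_i\ge|M|^2$, this bounds $m_i$. Together with (\ref{sch}) and (\ref{har}) we get
\begin{equation}\label{one}
0<m_i\le C,\qquad\|\vfi_i\|_{C^1}\le C,\qquad\vfi_i\ge1/C .
\end{equation}
Testing (\ref{phi}) with $v^2/\vfi_i$, for smooth $v$, gives the classical ground state identity
$$
Q_i(v,v)=\int_M\vfi_i^2\,\mathbf a\nabla\frac v{\vfi_i}\cdot\nabla\frac v{\vfi_i}+m_i\int_M\frac{v^2}{\vfi_i}.
$$
If $\int_Mv=0$, then $v/\vfi_i$ has zero mean with respect to $\vfi_i\,dy$. The Poincar\'e inequality and (\ref{one}) then yield
\begin{equation}\label{coer}
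Q_i(v,v)\ge C^{-1}\|v\|_{H^1}^2\qquad\hbox{whenever }v\in H^1(M),\ \int_Mv=0,
\end{equation}
however small $m_i$ may be.

{\it Step 2. Two adjacent layers.} For $1\le i<L$ put
$$
\omega_i=s_i+s_{i+1}+\|g_{i+1}-g_i\|_{L_1(M)} .
$$
By (\ref{one}) we have $\|\delta_i\|_{C^1}\le Cs_i$. So the coefficients $\mathbf a,\mathbf b,c$ of $Q_i$ and $Q_{i+1}$ differ by at most $C(s_i+s_{i+1})$, and
\begin{equation}\label{diff}
|(Q_{i+1}-Q_i)(v,\psi)|\le C\omega_i\|v\|_{C^1}\|\psi\|_{C^1}.
\end{equation}
We test the equation for $\vfi_{i+1}$ with $\vfi_i$, and the equation for $\vfi_i$ with $\vfi_{i+1}$. By symmetry,
\begin{equation}\label{dm}
|m_{i+1}-m_i|=|(Q_{i+1}-Q_i)(\vfi_i,\vfi_{i+1})|\le C\omega_i .
\end{equation}

Now let $G$ be the sign of $\vfi_{i+1}-\vfi_i$. By (\ref{coer}) there is $\zeta$ with zero mean and $\|\zeta\|_{H^1}\le C$ such that $Q_i(\zeta,\psi)=\int G\psi$ for all $\psi$ with zero mean. By (\ref{phi}),
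$$
Q_i(\zeta,\vfi_i)=Q_{i+1}(\zeta,\vfi_{i+1})=0 .
$$
Using $\psi-\vfi_i\int\psi$ as a test function, we see that $Q_i(\zeta,\psi)=\int(G-\int G\vfi_i)\psi$ for every $\psi$. Thus $\|\zeta\|_{C^1}\le C$ by (\ref{sch}). Since $\vfi_{i+1}-\vfi_i$ has zero mean, (\ref{diff}) gives
\begin{equation}\label{dphi}
\|\vfi_{i+1}-\vfi_i\|_{L_1}=Q_i(\zeta,\vfi_{i+1}-\vfi_i)=(Q_i-Q_{i+1})(\zeta,\vfi_{i+1})\le C\omega_i .
\end{equation}

{\it Step 3. Summation.} For fixed $y$, the numbers $g_i(y)$ are the averages of $\partial_rf(y,\cdot)$ over consecutive intervals. So $\sum_i|g_{i+1}(y)-g_i(y)|$ is at most the essential variation of this function. Integrating in $y$, we obtain
\begin{equation}\label{sum}
\sum_i\omega_i\le2|Z|+|\partial_r^2f|(Z).
\end{equation}
The function $q=\partial_rw$ equals $q_i(y)=m_i/\vfi_i(y)$ in the $i$-th layer and vanishes outside the layers. By (\ref{one}), $\|q_i\|_{C^1}\le C$. By (\ref{dm}) and (\ref{dphi}), $\|q_{i+1}-q_i\|_{L_1}\le C\omega_i$. We add the variation inside the layers, the jumps across the two extreme graphs, and the jumps across the remaining graphs. The result is
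\begin{equation}\label{Dq}
\|q\|_\infty\le C,\qquad|Dq|(Z)\le C\Big(1+\sum_i\omega_i\Big).
\end{equation}

It remains to treat the derivatives in $y$. In the $i$-th layer we have $\nabla_yw=-qY$, where
$$
Y=\nabla h_{i-1}+(r-h_{i-1})\frac{\nabla\delta_i}{\delta_i}=(1-\theta)\nabla h_{i-1}+\theta\nabla h_i,\qquad\theta=\frac{r-h_{i-1}}{\delta_i}.
$$
Put $Y=\nabla h_0$ below the layers and $Y=\nabla h_L$ above them. Then $Y$ is bounded and continuous in $Z$. Since $|\nabla\theta|\le C/\delta_i$ and $|\nabla\delta_i|/\delta_i=|\nabla\vfi_i|/\vfi_i\le C$, it is Lipschitz with a uniform constant. The lemma now follows from (\ref{sum}) and (\ref{Dq}). \qed

\medskip
{\it Proof of Theorem \ref{main}.} {\it Step 1. The estimates.} Suppose that (\ref{est}) holds with no constant $C$. Then there are admissible $f_j$ with $\|\nabla f_j\|_\infty\le\Lambda$ such that $\mu_j(\Omega)\to\infty$, where $u_j=R_1f_j$ and, for open $V$,
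$$
\mu_j(V)=\|\nabla u_j\|_{L_\infty(V\cap\Omega)}+\frac{|D^2u_j|(V\cap\Omega)}{1+|D^2f_j|(\Omega)}\in[0,\infty].
$$
In case (D) the boundary values may depend on $j$. Subtracting constants and taking a subsequence, we may assume that the $f_j$ are uniformly bounded on $\Omega$ and that $X$ is fixed.

The set functions $\mu_j$ are subadditive and $\bar\Omega$ is compact. So there are $x\in\bar\Omega$ and radii $\rho_j\to0$ such that $\mu_j(B_{\rho_j}(x))\to\infty$ along a subsequence. In particular, $B_{\rho_j}(x)$ meets a leaf of $u_j$. Let $N$ be given by Lemma \ref{tube}.

Fix $j$, and let $\tau_0<\dots<\tau_L$ divide $(\inf_Nu_j,\sup_Nu_j)$ into intervals shorter than $\ep$. The function $w$ of Lemma \ref{key}, built on the graphs $h_{\tau_i}$, satisfies $|w-u_j|\le\ep$ in $N$. We let $\ep\to0$ and use lower semicontinuity. The change of variables is smooth, and $|\partial_r^2f_j|(Z)\le C(1+|D^2f_j|(\Omega))$. We obtain $\mu_j(N)\le C$ with $C$ independent of $j$, a contradiction. Hence (\ref{est}) holds and $u$ is admissible.

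{\it Step 2. The facets.} This argument is standard, cf.\ \cite{Ja}. Let $F$ be a concave facet of level $\tau$, and let $V$ be a compact neighborhood of $F$ with $u<\tau$ on $V\setminus F$. For $\tau'<\tau$ close to $\tau$, the nonempty open set $F'=V\cap\{u>\tau'\}$ stays away from the relative boundary of $V$. For almost every such $\tau'$, (\ref{cal}) gives
$$
P(F')=\int_{F'}(f-u)\le\Lambda'|F'| .
$$
By the relative isoperimetric inequality, either $|F'|\ge|\Omega|/2$ or $|F'|^{1-1/n}\le CP(F')$. In both cases $|F'|\ge1/C$. As $\tau'\uparrow\tau$, the sets $F'$ decrease to $F$, and $P(F')\to P(F)$ by (R). This yields $|F|\ge1/C$ and (\ref{fac}). Convex facets are treated in the same way. Since essential facets are disjoint, their number is finite. \qed

\section{The one-dimensional flow}

{\it Proof of Theorem \ref{oned}.} Let $f$ be admissible and $u=R_tf$. Let $\Gamma$ consist of $0$, $1$ and the points near which $u$ is not constant. By Theorem \ref{main}, $u=f$ on $\Gamma$, and $u$ is constant on the complementary intervals. Thus $u$ is a uniform limit of piecewise affine interpolants of $f$. It follows that $|D^2u|(\Omega)\le|D^2f|(\Omega)$ and that $u$ has no more changes of monotonicity than $f$. Also, $u_x=f_x$ a.e.\ on $\{u_x\ne0\}$.

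We now split the time step as in \cite[Lemma 5.4]{KMR}. Let $u^1=R_tf$ and $u^2=R_su^1$, with fields $z^1$ and $z^2$. Almost everywhere on $\{u^2_x\ne0\}$ we have $u^1_x=u^2_x$, and so $z^1=z^2=\sgn u^2_x$ there. The field $(tz^1+sz^2)/(t+s)$ therefore shows that $u^2=R_{t+s}f$. The exponential formula \cite{Br73} gives $u(t)=\lim_k(R_{t/k})^ku_0=R_tu_0$. The assertions on facets follow from Theorem \ref{main}.

Fix $t>0$. The field $z$ in (\ref{cal}) is Lipschitz, so the supports of the positive and negative parts of $u_x$ are at a positive distance. The essential facets are the closures of those complementary intervals of $\Gamma$ which have one endpoint in each support, and $u$ is monotone between them. The elements of $-\partial\cJ(u)$ are the derivatives of $H^1$ selections of $\sgn u_x$. Every such selection takes prescribed opposite values $\pm1$ at the ends of an essential facet. Hence $\partial_x(\sgn\bar\circ\,u_x)$ is the element of least norm. Formula (\ref{right}), and differentiability outside a countable set, follow from \cite[Chapter III]{Br73}.

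For the last assertion, take a smooth $u_0\ge0$ vanishing at $0$ and $1$, which is nondecreasing up to a flat top and then decreasing. Let it be constant on infinitely many intervals of its rising part, with heights $c_k\downarrow0$. By (\ref{cal}), until extinction we have $u(t)=\min(u_0,c(t))$, where $\int(u_0-c(t))^+=2t$. When $c(t)=c_k$, the left and right derivatives of $c$ are $-2/|\{u_0>c_k\}|$ and $-2/|\{u_0\ge c_k\}|$, and these are different. \qed

\section{Examples}

Both parts of Theorem \ref{sharp} rest on one mechanism. A fast oscillation across level surfaces spreads along them. It contributes little to $|D^2u|$ where the surfaces are far apart, and much where they are close. In Theorem \ref{main} this effect is limited by (\ref{one}).

Let $\sigma$ be smooth, with $\nabla\sigma\ne0$, near a compact set $K$. For smooth $v$ supported in $K$ we write
$$
v^{[k]}=k^{-2}v\sin k\sigma,\qquad\|v\|_\sigma=\int|v|\,|\nabla\sigma|^2dx .
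$$
As $k\to\infty$, we have
\begin{equation}\label{osc}
\|v^{[k]}\|_{C^1}\to0,\qquad\|D^2v^{[k]}\|_{L_1}\to\tfrac2\pi\|v\|_\sigma .
\end{equation}
Let $u^0=U(\sigma)$, where $U$ is smooth and $U'(\sigma)\ne0$ on $K$. Let $\Pi$ be the orthogonal projection onto $(\nabla\sigma)^\perp$. We put $\nu[w]=\nabla w/|\nabla w|$ and
\begin{equation}\label{D}
\cD v=\dv\frac{\Pi\nabla v}{|\nabla u^0|}=|\nabla\sigma|\dv_\Sigma\frac{\nabla_\Sigma v}{|\nabla\sigma|\,|\nabla u^0|}.
\end{equation}
Here $\Sigma$ stands for the level surfaces of $\sigma$, and the second form follows from the coarea formula.

\begin{lemma}\label{wkb}
For large $k$ we have
$$
\dv\nu[u^0+v^{[k]}]=\dv\nu[u^0]+(\cD v)^{[k]}+e_k,
$$
where $e_k$ is supported in $K$ and $\|D^ie_k\|_\infty\le Ck^{i-3}$ for $i=0,1,2$. The bounds are uniform if $U$ and $v$ depend smoothly on a parameter from a compact interval.
\end{lemma}

{\it Proof.} Below, $b_1,b_2,b_3$ denote smooth functions of $(x,k\sigma(x),1/k)$ which are periodic in the second argument. The gradient of $u^0+v^{[k]}$ is a positive multiple of $\nabla u^0+\lambda\nabla v$, where
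$$
\lambda=\frac{k^{-2}\sin k\sigma}{1+k^{-1}v\cos(k\sigma)/U'(\sigma)}=k^{-2}\sin k\sigma+k^{-3}b_1 .
$$
By Taylor's formula, $\nu[u^0+v^{[k]}]=\nu[u^0]+\lambda W+k^{-4}b_2$, where $W=\Pi\nabla v/|\nabla u^0|$. Since $W\cdot\nabla\sigma=0$, differentiation of $\lambda$ along $W$ produces no factor $k$ and annihilates the leading term. Hence $e_k=k^{-3}b_3$. \qed

\subsection{A proof of Theorem \ref{sharp}(a)}

It suffices to take $n=8$, because we may add variables on which nothing depends.

{\it Step 1. The foliation.} For $x=(x',x'')\in\bR^4\times\bR^4$ write $|x'|=r\cos(\frac\pi4+\theta)$ and $|x''|=r\sin(\frac\pi4+\theta)$. Then $\{\theta=0\}$ is the Simons cone. By \cite{BDG} and \cite[Theorem 2.1]{HS}, the region $\{\theta>0\}$ contains a smooth $O(4)\times O(4)$-invariant minimal hypersurface $S$, which meets every ray of this region once and transversally. We write it as $r=\varrho(\theta)$. For large $r$ it is a graph over the cone, with $\theta\to0$ and $r\,d\theta/dr\to0$. In the variable $\log r$ the minimal surface equation reads
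$$
\frac{\ddot\theta}{1+\dot\theta^2}+7\dot\theta+6\tan2\theta=0 .
$$
The eigenvalues at the origin are $-3$ and $-4$. They are not resonant, so by Poincar\'e's theorem the equation is analytically linearizable there. Hence, for large $r$, the surface $S$ is given by $\theta=g(1/r)$, where $g$ is analytic near $0$ and $g(s)=\alpha s^\kappa+\dots$, with $\alpha>0$ and $\kappa\in\{3,4\}$.

Let $G$ be the odd function equal to $\varrho^{-\kappa}$ for $\theta>0$. Near zero, $G(\theta)$ is $\theta$ times an analytic function of $|\theta|^{1/\kappa}$, and $G'(0)=1/\alpha$. Take a smooth positive function $\beta$ on $(0,1]$ which equals $r^\kappa$ for $r\le\frac12$ and is constant near $1$. We set
$$
\sigma=\beta(r)G(\theta).
$$
For a small $\sigma_0>0$ we have $\nabla\sigma\ne0$ in $\{|\sigma|<\sigma_0\}\setminus\{0\}$. In this set we put $H=\dv\nu[\sigma]$. For $r\le\frac12$ the level surfaces of $\sigma$ are the cone and the dilates of $S$ and of its mirror image, so $H=0$ there.

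Away from the origin, and for small $\mu\ge0$, the surface $\{\sigma=\mu^\kappa\}$ is the graph
\begin{equation}\label{graph}
\theta=g\big(\mu\beta(r)^{-1/\kappa}\big).
\end{equation}
The right-hand side is $\mu^\kappa$ times a smooth function of $(r,\mu)$. The cone is minimal, so the same is true of $H$. Consequently, near the cone and away from the origin, both $\sigma$ and $H$ are of the form $\theta$ times a smooth function of $(r,|\theta|^{1/\kappa})$. Such functions are $C^1$, and their second derivatives are $O(|\theta|^{1/\kappa-1})$, hence integrable. Near the origin $\sigma$ is homogeneous of degree $\kappa$. Thus $\sigma$ and $H$ are of class $C^1\cap W^{2,1}$.

Choose a smooth nondecreasing $U$ with $U(s)=s$ near $0$, and $\zeta\in C^\infty_0(-\sigma_0,\sigma_0)$ with $0\le\zeta\le1$, such that $\zeta=1$ on the support of $U'$. Put
$$
u^0=U(\sigma),\qquad z^0=\zeta(\sigma)\nu[\sigma],\qquad f^0=u^0-\zeta(\sigma)H-\zeta'(\sigma)|\nabla\sigma| .
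$$
Then $u^0,f^0\in C^1(\bar B)\cap W^{2,1}(B)$. The field $z^0$ is bounded, continuous outside the origin, and tangent to $\partial B$. So its divergence has no singular part, and (\ref{cal}) holds with $t=1$.

{\it Step 2. Amplification.} Let $V(r)$ be smooth, zero near $r=0$, with $V'(1)=0$. Put $v=b(\sigma)V(r)$, where $0\le b\in C_0^\infty(s,2s)$ and $\int b=1$. On the cone, $1/|\nabla\sigma|$ equals $\phi(r)=\alpha r/\beta(r)$, and the area element is $c\,r^6dr$. By (\ref{D}), (\ref{graph}) and the coarea formula, as $s\to0$,
$$
\|v\|_\sigma\to c\int_0^1|V|\frac{r^6}\phi\,dr,\qquad\|v-\cD v\|_\sigma\to c\int_0^1|\cL V|\frac{r^6}\phi\,dr,
$$
where $\cL V=V-(r^6\phi)^{-1}(r^6\phi^2V')'$.

Let $V_0$ solve $\cL V_0=0$ on $(0,1]$ with $V_0(1)=1$ and $V_0'(1)=0$. For $r\le\frac12$ this equation reads
$$
r^2V_0''+(8-2\kappa)rV_0'=\alpha^{-1}r^{\kappa+1}V_0 .
$$
The origin is a regular singular point with exponents $0$ and $2\kappa-7=\pm1$. Hence $|V_0|+r|V_0'|\le C/r$. Take $V=\psi(r/\delta)V_0$, where $\psi$ is smooth, $\psi=0$ on $[0,1]$ and $\psi=1$ on $[2,\infty)$. Then $\cL V$ is supported in $[\delta,2\delta]$, where $|\cL V|\le C\phi\,\delta^{-3}$. So the second limit above is $O(\delta^4)$, while the first one stays away from zero as $\delta\to0$.

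We choose first $\delta$, then $s$, and we normalize. In this way we obtain smooth functions $v_j$, supported in disjoint sets $\{s_j<\sigma<2s_j\}$ on which $u^0=\sigma$, such that
$$
\|v_j\|_\sigma=1,\qquad\|v_j-\cD v_j\|_\sigma\le2^{-j},\qquad\partial_rv_j=0\ \hbox{ on }\partial B.
$$

{\it Step 3. Superposition.} Let $e_{k_j}$ be the error of Lemma \ref{wkb} for $v_j$, and put
$$
u=u^0+\sum_jv_j^{[k_j]},\qquad f=f^0+\sum_j\big((v_j-\cD v_j)^{[k_j]}-e_{k_j}\big).
$$
Let $z=\nu[u]$ on the supports of the $v_j$, and $z=z^0$ elsewhere. If $k_j$ grows fast enough, then by (\ref{osc}) the first series converges in $C^1$, the second one converges in $C^1\cap W^{2,1}$, and the corrections to $z^0$ are uniformly summable. Lemma \ref{wkb} shows that (\ref{cal}) holds with $t=1$. Moreover, $z$ is tangent to $\partial B$. Thus $u=R_1f$. On the other hand, the supports are disjoint, so
$$
|D^2(u-u^0)|(B)\ge\sum_j\|D^2v_j^{[k_j]}\|_{L_1}=\infty.\eqno\Box
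$$

\subsection{A proof of Theorem \ref{sharp}(b)}

It suffices to take $n=2$. We first work in a large torus, and rescale at the end.

{\it Step 1. Eccentric circles.} Fix $e\in(0,1)$. Let $c(R)$ be a smooth curve in $\bR^2$ with $|c'|\le e$, such that $c'=(e,0)$ on $[3,4]$ and $c'=0$ outside $[2,5]$. The circles $x=c(R)+R(\cos\theta,\sin\theta)$ are nested. They define a function $R(x)$, smooth where it is positive, which will play the role of $\sigma$. We have $\dv\nu[R]=1/R$. In the annulus $\{3\le R\le4\}$,
$$
|\nabla R|=1/J,\qquad dx=RJ\,dR\,d\theta,\qquad\hbox{where }J=1+e\cos\theta .
$$
Let $z^0=\zeta(R)\nu[R]$, where $\zeta\in C_0^\infty(0,10)$, $|\zeta|\le1$, $\zeta=-1$ on $[\frac12,7]$ and $\zeta=1$ on $[8,9]$. Choose smooth functions $\gamma^\pm$, equal to $-1/R$ on $[2,5]$ and constant on $[0,1]$ and on $[6,\infty)$, such that
$$
\gamma^-(R)\le\dv z^0\le\gamma^+(R).
$$
Fix $T\in(0,1)$ with $T|(\gamma^\pm)'|<1$. Let $U$ be smooth and nonincreasing, constant on $[0,\frac12]$ and zero on $[7,\infty)$. We require that $U'=-1$ on $[1,2]\cup[5,6]$, and that $U'\le-T/R^2$ on $[2,5]$, with equality on $[3,4]$.

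{\it Step 2. Amplification.} For $u^0=U(R)-t/R$ and $t<T$, formula (\ref{D}) gives
$$
\cD v=(T-t)^{-1}J^{-1}(J^2v_\theta)_\theta\qquad\hbox{in }\{3\le R\le4\}.
$$
Let $v=b(R)V(\theta,t)$ solve $v_t=\cD v$. Here $0\le b\in C_0^\infty(3,4)$ is nonzero, and $V(\cdot,0)\ge0$ is smooth, has integral $1$, and is supported in $\{J\ge1\}$. In the time variable $\log\frac T{T-t}$ this is an autonomous, uniformly parabolic equation on the circle, and it conserves $\int VJ\,d\theta$. So $V\ge0$, and as $t\uparrow T$ it converges uniformly to a constant which is at least $1/(2\pi)$. The norm $\|v(t)\|_R$ is a fixed multiple of $\int V/J\,d\theta$. Since $\int d\theta/J=2\pi(1-e^2)^{-1/2}$, we get
$$
\lim_{t\uparrow T}\|v(t)\|_R\ge(1-e^2)^{-1/2}\|v(0)\|_R .
$$
Thus for every $j$ there are $e$ and a nondegenerate compact interval $I\subset(0,T)$ such that
\begin{equation}\label{amp}
\|v(t)\|_R\ge4^j\|v(0)\|_R\qquad\hbox{for }t\in I .
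\end{equation}

{\it Step 3. Barriers.} Let $u$ solve (\ref{flow}) with any bounded datum $u_0\ge0$ which equals $U(R)+v(0)^{[k]}$ on $\{R<10\}$. Let $\chi$ be smooth and nondecreasing, zero for $R\le8$ and equal to $\sup u_0$ for $R\ge9$. For $0\le t\le\max I$ we put
$$
w^-=U+t\gamma^-+v^{[k]}-C_1k^{-3}t,\qquad w^+=U+\chi+t\gamma^++v^{[k]}+C_1k^{-3}t .
$$
These functions are constant in $x$ outside $\{R<10\}$. Let $z=\nu[u^0+v^{[k]}]$ in $\{3<R<4\}$, and $z=z^0$ elsewhere. By the choices in Step 1, $z\cdot\nabla w^\pm=|\nabla w^\pm|$ for large $k$. Hence $-\dv z\in\partial\cJ(w^\pm)$.

By Lemma \ref{wkb}, we have $w^-_t\le\dv z\le w^+_t$ for a suitable $C_1$, which is independent of $k$ and of $u_0$. Moreover, $w^-\le u_0\le w^+$ at $t=0$. The comparison principle \cite{ACM} gives $w^-\le u\le w^+$, and therefore
\begin{equation}\label{close}
|u-u^0-v^{[k]}|\le C_1k^{-3}\qquad\hbox{in }\{3<R<4\}\times I .
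\end{equation}
Take $\psi\in C_0^\infty(\{3<R<4\})$ with $0\le\psi\le1$ and $\psi=1$ on the support of $b(R)$. By (\ref{close}) and the Riemann--Lebesgue lemma,
$$
\int u\,\Delta(\psi\sin kR)=\int\Delta(u^0+v^{[k]})\,\psi\sin kR+O(k^{-1})\ \to\ -\tfrac12\|v(t)\|_R,
$$
uniformly for $t\in I$. The left-hand side is at most $\sqrt2\,|D^2u(t)|(\Omega)$ in absolute value. So, for large $k$,
\begin{equation}\label{low}
|D^2u(t)|(\Omega)\ge\tfrac14\|v(t)\|_R\qquad\hbox{for }t\in I,
\end{equation}
whatever $u_0$ is outside $\{R<10\}$.

{\it Step 4. Superposition.} The flow is invariant under the scaling $u\mapsto\lambda u(x/\ell,t/(\lambda\ell))$, and so are (\ref{amp}) and (\ref{low}). Take disjoint discs $B_j\subset\bT^2$. For the $j$-th construction, choose $\ell$ so that the rescaled set $\{R<10\}$ fits into $B_j$. Next choose $\lambda$ so small that the rescaled $U(R)$ has $C^2$ norm at most $2^{-j}$, and that the rescaled interval $I_j$ lies in $(0,2^{-j})$. The equation for $v$ is linear, so we may normalize the rescaled $v$ by $\|v(0)\|_R=2^{-j}$. Finally, take $k$ so large that (\ref{low}) holds and, by (\ref{osc}), the norm of $v(0)^{[k]}$ in $C^1\cap W^{2,1}$ is at most $C2^{-j}$.

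Let $u_0$ be the sum of the resulting bumps. Then $u_0\ge0$ and $u_0\in C^1\cap W^{2,1}$. By (\ref{amp}) and (\ref{low}), $|D^2u(t)|(\Omega)\ge2^{j-2}$ for all $t\in I_j$. \qed

\end{document}
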